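# On a problem of Brezis: the gradient of a total variation minimizer is BV up to dimension seven, but not in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brezis asked whether the minimizer $u$ of the Rudin–Osher–Fatemi functional satisfies $\nabla u\in BV$ when the datum is smooth. We prove that it does in every smooth bounded domain of dimension at most seven. We also show that the answer is negative in every sufficiently large dimension.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a smooth bounded domain, and let $u$ be the minimizer of
$$\int_\Omega|Du|+\frac12\int_\Omega(u-f)^2 .$$

**Known results.** Caselles, Chambolle and Novaga [4] proved for $N\le7$ that $u$ inherits Lipschitz continuity from $f$, locally, and globally if $\Omega$ is convex. Mercier [13] obtained continuity results in all dimensions. Porretta [14] proved, for every $N$ and $\Omega$, that
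$$\|\nabla u\|_\infty\le C_\Omega(1+\|\nabla f\|_\infty).\tag{1.1}$$

The gradient can jump even when $N=1$ and $f$ is smooth. For $N=1$ and smooth $f$, Brezis [2] proved that $u'\in BV$; see also [17]. Whether $\nabla u\in BV$ for smooth $f$ when $N\ge2$ is one of the problems in his list [3]. To my knowledge it has not been decided in any dimension $N\geq2$.

**Theorem A.** *Let $2\le N\le7$. If $f\in W^{1,\infty}(\Omega)$ and $\nabla f\in BV(\Omega)$, then $\nabla u\in BV(\Omega)$ and*
$$|D^2u|(\Omega)\le C\big(1+|D^2f|(\Omega)\big),$$
*where $C$ depends only on $\Omega$ and on a bound for $\|f\|_{W^{1,\infty}}$.*

**Theorem B.** *There is $N_0$ such that, for every $N\ge N_0$ and every smooth bounded domain $\Omega\subset\mathbb R^N$, there exists $f\in C^\infty(\overline\Omega)$ with $\nabla u\notin BV_{\rm loc}(\Omega)$.*

We do not compute $N_0$, and the dimensions $8\le N<N_0$ remain open.

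**Method.** We use the Lipschitz bound (1.1) from [14] and the Jacobi equation, which acts along the level sets and is linear in $1/|\nabla u|$. Indeed, put $\nu=\nabla\Phi/|\nabla\Phi|$ and $\mathcal H\Phi=\operatorname{div}\nu$, and let $L=\Delta+|A|^2$ be the Jacobi operator of a level set of $\Phi$. Then
$$LV=-V\,\partial_\nu\mathcal H\Phi,\qquad V=1/|\nabla\Phi|.\tag{1.2}$$
For $\Phi=u$ this reads $-LV+(\partial_\nu f)V=1$, which is equivalent to the unregularized form of the equation for $|\nabla u|^2$ that Porretta [14] obtains by Bernstein's method.

Theorem A follows by comparing the positive solutions of a difference version of the Jacobi equation on neighbouring level sets. For Theorem B, a weighted maximum principle based on (1.2) lets us prescribe a singular level set, at which infinitely many flat zones of $u$ are forced to accumulate.

The counterexample borrows several ideas:

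- Angenent's shrinking torus [1] and the one-sided perturbations of shrinkers in [5];
- Ilmanen's approximation of mean curvature flow by minimal hypersurfaces [9], and barriers in the spirit of Lawlor [10];
- the slowly varying cross-sections of Simon [15] and Székelyhidi [16].

Minimizing cones of the kind used in §4 are studied by Zhang [18], building on work of Carlotto–Schulz, Firester–Tsiamis and Lai–Wei. We prove what we need about them.

## 2. Standard facts

Let $f$ be Lipschitz. For minimizing sets we use open representatives, and $\partial F$ denotes the closure of the reduced boundary in $\Omega$.

**(F1)** The sets $E_t^-=\{u>t\}$ and $E_t^+=\{u\ge t\}$ are, up to null sets, the smallest and largest minimizers of
$$\mathcal E_t(F)=\operatorname{Per}(F;\Omega)+\int_F(t-f).$$
The map $f\mapsto u$ is an $L^2$ contraction. See [4] and its references.

**(F2)** Minimizers of $\operatorname{Per}(F;\Omega)+\int_Fg$ with $\|g\|_{W^{1,\infty}}\le M$ have the following properties [12].

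- They satisfy uniform density estimates and form a compact class, with local Hausdorff convergence of the boundaries.
- Each boundary is $C^{2,1/2}$ outside a closed singular set of dimension at most $N-8$. A point where it is touched from one side by a $C^1$ hypersurface is regular.
- Near regular points of a limit, convergence is $C^2$ with multiplicity one.

For $N\le7$ these statements hold up to $\partial\Omega$, and $\partial F$ is a compact hypersurface meeting $\partial\Omega$ orthogonally, exactly along its boundary [6, 7, 8].

**(F3)** Suppose two nested sets minimize the same functional, and a regular point of one boundary lies on the other. Then the boundaries coincide near that point. This follows from (F2), the strong maximum principle and Hopf's lemma.

**(F4)** Let $\Phi$ be smooth with $\nabla\Phi\ne0$ in an open set $O$. If $F$ minimizes $\mathcal E_t$ and $\Phi|_{\overline F}$ has a local maximum at $P\in O\cap\Omega$, then $\mathcal H\Phi(P)\le f(P)-t$.

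In integrated form: suppose $Y=F\cap O\cap\{\Phi>c\}\Subset O$ has positive measure and $\mathcal H\Phi>0$ on $Y$. Then removing $Y$ from $F$ strictly decreases the perimeter. This is the divergence theorem for $\nabla\Phi/|\nabla\Phi|$, and isolated critical points of $\Phi$ do not affect it.

A *leaf* is a connected component of some $\partial E_t^\pm$. Since $u$ is continuous, $u=t$ on such a leaf. The family $\{E_t^\pm\}$ is closed under limits, so the union of all leaves is closed in $\Omega$ by (F2). By the coarea formula,
$$u\text{ is locally constant outside the union of the leaves.}\tag{2.1}$$

## 3. Proof of Theorem A

By extension, mollification, (F1) and lower semicontinuity, we may assume that $f$ is smooth. Constants depend only on $\Omega$ and on $M\geq\|f\|_{W^{1,\infty}}$. By (F3), distinct leaves are disjoint.

### Step 1. Finitely many charts

Let $\mathcal K$ be the family of all boundary components of all minimizers in (F2) with $\|g\|_{W^{1,\infty}}\le2M$. It is compact in $C^2$ and contains every leaf.

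Fix $\Sigma_0\in\mathcal K$. Flow a nearby smooth hypersurface $\Sigma$ along a smooth vector field that is transversal to $\Sigma_0$ and tangent to $\partial\Omega$. This gives coordinates $(x,z)\in\Sigma\times(-\delta,\delta)$ on a neighbourhood of $\Sigma_0$ in $\overline\Omega$. After reparametrizing the flow lines, Lebesgue measure is $dx\,dz$, where $dx$ is a smooth probability measure on $\Sigma$.

A sufficiently thin closed tube $T$ around $\Sigma_0$ has two properties.

1. Every member of $\mathcal K$ contained in $T$ is a graph $z=h(x)$ over $\Sigma$, with $\|h\|_{C^2}\le C$.
2. If two such graphs are boundary components of nested minimizers, these minimizers lie locally on the same side of their graphs.

Indeed, members of $\mathcal K$ in shrinking tubes converge in $C^2$ to $\Sigma_0$, and nested minimizers that both have $\Sigma_0$ as a boundary component lie on the same side of it. By compactness, finitely many such tubes suffice to contain every member of $\mathcal K$.

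Fix one tube that contains a leaf. Let $W$ be the closed region between its lowest and highest leaves. A leaf meeting $W$ lies in $W$, because leaves are connected and disjoint. Orient $z$ so that the sets $E_t^\pm$ lie below their leaves. A vertical line going upward in $W$ can then only exit $\{u>t\}$, so $u$ is nonincreasing in $z$ on $W$.

We shall prove that
$$|D(\chi_W\nabla u)|(\Omega)\le C\big(1+|D^2f|(\Omega)\big).\tag{3.1}$$
This suffices. The regions $W_1,\dots,W_l$ have bounded perimeter and cover all leaves. By (2.1),
$$\nabla u=\sum_i\chi_{W_i}\nabla u\prod_{j<i}(1-\chi_{W_j})\quad\text{a.e.},$$
and we conclude by (1.1) and the product estimate in $BV\cap L^\infty$.

### Step 2. The difference equation

Take any leaves $h_0<\dots<h_k$ in $W$, including the two extreme ones, with levels $t_0\ge\dots\ge t_k$. Let $F(x,z,p)$ be the area integrand. For every $\psi\in H^1(\Sigma)$,
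$$\int_\Sigma F_p(x,h_i,\nabla h_i)\cdot\nabla\psi+F_z(x,h_i,\nabla h_i)\psi=\int_\Sigma(f(x,h_i)-t_i)\psi .$$
Put
$$\delta_i=\int_\Sigma(h_i-h_{i-1}),\qquad \phi_i=\frac{h_i-h_{i-1}}{\delta_i},\qquad\gamma_i=\frac{t_{i-1}-t_i}{\delta_i}.$$
Then $\phi_i>0$ and $\int\phi_i=1$, and $0\le\gamma_i\le C$ by (1.1). Subtracting consecutive equations gives
$$B_i(\phi_i,\psi)=\gamma_i\int_\Sigma\psi,\tag{3.2}$$
where
$$B_i(\phi,\psi)=\int_\Sigma Q_i\big[(\phi,\nabla\phi),(\psi,\nabla\psi)\big]-c_i\phi\psi .$$
Here $Q_i$ is the average of $D^2_{(z,p)}F$ along the segment from $(h_{i-1},\nabla h_{i-1})$ to $(h_i,\nabla h_i)$, and $c_i(x)$ is the average of $f_z(x,\cdot)$ over $[h_{i-1}(x),h_i(x)]$.

The forms $B_i$ are symmetric and uniformly elliptic, with $\|Q_i\|_{C^1}+\|c_i\|_\infty\le C$. The weak Harnack inequality and the regularity estimates for conormal problems on the compact connected manifold $\Sigma$ give
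$$\phi_i\ge c>0,\qquad\|\phi_i\|_{C^1}\le C.\tag{3.3}$$

Testing (3.2) with $\phi_ig^2$ gives
$$B_i(\phi_ig,\phi_ig)=\int\phi_i^2\,(Q_i)_{pp}\nabla g\cdot\nabla g+\gamma_i\int\phi_ig^2 .$$
By (3.3) and Poincaré's inequality,
$$B_i(v,v)\ge c\|v\|_{H^1}^2\qquad\text{whenever }\int v=0.\tag{3.4}$$
This bound is uniform even when $\gamma_i=0$, that is, across a flat zone.

### Step 3. Comparing consecutive layers

Set $e_i=\delta_i+\delta_{i+1}+\|c_{i+1}-c_i\|_{L^1}$. Then
$$\sum_ie_i\le C+2\int_W|f_{zz}|\le C\big(1+|D^2f|(\Omega)\big).\tag{3.5}$$
By (3.3), $\|Q_{i+1}-Q_i\|_\infty\le C(\delta_i+\delta_{i+1})$. Hence the mean-zero function $v=\phi_{i+1}-\phi_i$ satisfies
$$\Big|B_i(v,\psi)-(\gamma_{i+1}-\gamma_i)\int\psi\Big|=|(B_{i+1}-B_i)(\phi_{i+1},\psi)|\le Ce_i\|\psi\|_{C^1}.\tag{3.6}$$
Take $\psi=\phi_i$. Since $B_i(v,\phi_i)=\gamma_i\int v=0$, we get $|\gamma_{i+1}-\gamma_i|\le Ce_i$.

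Next, (3.4) provides a mean-zero $\psi$ and a constant $\ell$ such that $B_i(\psi,g)=\int(\operatorname{sgn}v-\ell)g$ for all $g$. Taking $g=\phi_i$ shows that $|\ell|\le1$. Thus $\|\psi\|_{C^1}\le C$, by (3.4) and elliptic regularity. Now (3.6) gives $\|v\|_{L^1}=B_i(v,\psi)\le Ce_i$.

Consequently the functions $m_i=\gamma_i/\phi_i$ satisfy
$$\|m_{i+1}-m_i\|_{L^1}\le Ce_i.\tag{3.7}$$

### Step 4. Interpolation

Define a continuous function on $W$ by
$$\tilde u(x,z)=t_{i-1}-m_i(x)\big(z-h_{i-1}(x)\big)\qquad\text{for }h_{i-1}\le z\le h_i .$$
We have $\|m_i\|_{C^1}\le C$ and $|D^2m_i|\le C/\delta_i$, while $|z-h_{i-1}|\le C\delta_i$ in the $i$-th layer. So the first and second derivatives of $\tilde u$ are uniformly bounded inside the layers. Across the graph of $h_i$, the gradient jumps by at most $C|m_{i+1}-m_i|$. By (3.5) and (3.7), estimate (3.1) holds for $\tilde u$.

By (2.1), every value of $u$ on $W$ is taken on a leaf in $W$. We can therefore choose the leaves so that $\max_i(t_{i-1}-t_i)\to0$. Since $u$ is monotone in $z$, we then have $\tilde u\to u$ uniformly on $W$. Lower semicontinuity gives (3.1). ∎

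## 4. An entire area-minimizing hypersurface

The rest of the paper proves Theorem B, with new notation. Write
$$\xi=(x,q)\in\mathbb R^{n-2}\times\mathbb R^3=\mathbb R^{n+1},\qquad G=O(n-2)\times O(2)\times O(1).$$
An *entire minimizer* is a set that minimizes perimeter under compact perturbations. We use the following fact.

**(U)** If an entire minimizer $E$ has smooth connected boundary, then any compact perturbation $F$ with the same perimeter equals $E$.

Indeed, $E\cap F$ and $E\cup F$ are also minimizers. By (F3) their boundaries contain $\partial E$, and equality of perimeters leaves room for nothing else.

**Proposition 4.1.** *For all large $n$ there are a $G$-invariant entire minimizer $E$ with smooth connected boundary $\Gamma$, a number $\kappa>1$, and $G$-invariant functions $\Phi_1\in C^\infty(\mathbb R^{n+1})$ and $\Phi_0\in C^\infty(\mathbb R^{n+1}\setminus0)$, with the following properties.*

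**(a)** *$\overline E\cap\{x=0\}=\emptyset$, and $E\cap\{q=0\}$ is nonempty and bounded.*

**(b)** *$E=\{\Phi_1<0\}$, and $0$ is a regular value of $\Phi_1$. The function $\Phi_0$ is homogeneous of degree $2\kappa$ and has no critical points. At infinity, $\nabla^j(\Phi_1-\Phi_0)=O(|\xi|^{2\kappa-1-j})$ for all $j$.*

**(c)** *The quotient $\mathcal H\Phi_0/\Phi_0$ extends to a smooth positive function on $\mathbb R^{n+1}\setminus0$. The same holds for $\mathcal H\Phi_1/\Phi_1$ on a neighbourhood of $\Gamma$.*

**(d)** *$E$ is a limit of entire minimizers $E'\supset\overline E$ with smooth connected boundaries, such that $\{\Phi_1\le M\}\setminus E'$ is bounded for every $M$. The same holds for the pair $(\mathbb R^{n+1}\setminus\overline E,-\Phi_1)$.*

**(e)** *For $b>0$ outside a discrete set, $L_\Gamma:C^{2,1/2}_b\to C^{0,1/2}_{b-2}$ has a bounded right inverse. Here the subscript $b$ denotes the weighted Hölder space with growth $|\xi|^b$.*

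### 4.1. Mean curvature flow as the limit $n\to\infty$

Put $\tau=|\xi|^2/(2n)$, $a=\log\tau$ and $\omega=q/\sqrt\tau$. The gradients of the coordinates $(a,\omega)$ have Gram matrix $\tau^{-1}(g^{ij})$, where
$$(g^{ij})=\operatorname{diag}\Big(\frac2n,\ I-\frac{\omega\otimes\omega}{2n}\Big).$$
Also $\tau\Delta a=(n-1)/n$ and $\tau\Delta\omega=-\omega/2$. For $\Phi=\Phi(a,\omega)$ and $Q=g^{ij}\Phi_i\Phi_j$, it follows that
$$\mathcal M_n\Phi:=\tau|\nabla\Phi|\,\mathcal H\Phi=\Phi_a-\frac12\omega\cdot\nabla_\omega\Phi+g^{ij}\Phi_{ij}-\frac{g^{ij}\Phi_iQ_j}{2Q}.\tag{4.1}$$
Where $\nabla_\omega\Phi\ne0$, this depends smoothly on $1/n$. The limit equation $\mathcal M_\infty\Phi=0$ is mean curvature flow of the level sets in $q\in\mathbb R^3$, with time $-\tau$.

**Lemma 4.2.** *Let $\varrho$ be smooth on $[a',a'']\times\mathbb R^3$ and constant for $|\omega|\ge B$. Assume that*
$$\|\varrho\|_{C^3}\le B,\qquad|\varrho|+|\nabla_\omega\varrho|\ge1/B,\qquad\mathcal M_n\varrho\ge-\varepsilon\ \text{ on }\{\varrho=0\},$$
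*where $\varepsilon\ge0$. If $\kappa\ge\kappa(B)$ and $n\ge n(B,\kappa)$, then $\Phi=e^{\kappa a}\varrho$ satisfies*
$$\nabla\Phi\ne0,\qquad\mathcal M_n\Phi\ge e^{\kappa a}(\varrho-\varepsilon)\qquad\text{on }\{\varrho\ge0\}.\tag{4.2}$$
*Consequently, if $F$ minimizes perimeter and $\varrho\le\varepsilon$ on $\overline F\cap\{a=a''\}$, then*
$$\varrho\le\max\{Be^{-\kappa(a-a')},\ \varepsilon e^{\kappa(a''-a)}\}\qquad\text{on }\overline F\cap\{a'\le a\le a''\}.\tag{4.3}$$

*Proof.* Let $R=e^{-\kappa a}\mathcal M_n\Phi-\kappa\varrho$.

On $\{0\le\varrho\le1/(2B)\}$ we have $|\nabla_\omega\varrho|\geq1/(2B)$, and $R=\mathcal M_\infty\varrho+O_{B,\kappa}(1/n)$ in $C^1$. On $\{\varrho=0\}$ we have $R=\mathcal M_n\varrho$, because mean curvature does not depend on the defining function. Following the gradient lines of $\varrho(a,\cdot)$ down to its zero set gives $R\ge-\varepsilon-C(B)\varrho$.

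On $\{\varrho\ge1/(2B)\}$ we have $\Phi_a>0$ for large $\kappa$, and (4.1) gives $|R|\le C(B)+C(B,\kappa)n^{-1/2}$. Choosing $\kappa$ and then $n$ large proves (4.2).

For (4.3), let $c>\max\{Be^{\kappa a'},\varepsilon e^{\kappa a''}\}$. The part of $F\cap\{\Phi>c\}$ in the shell $a'<a<a''$ is compactly contained in the shell, and $\mathcal H\Phi>0$ on it. By (F4) it is null. ∎

### 4.2. Cones close to a shrinking torus

We use Angenent's shooting method [1], keeping track of a sign change so that the solution persists for finite $n$.

Write $\omega=(\omega',z)$ and $r=|\omega'|$. For $a$-independent surfaces of revolution, the equation $\mathcal M_\infty=0$ reads
$$\dot z=\cos\theta,\qquad\dot r=-\sin\theta,\qquad\dot\theta=k:=\frac z2\sin\theta+\Big(\frac r2-\frac1r\Big)\cos\theta .$$
Start at $(z,r,\theta)=(0,R,0)$ with $R>\sqrt2$. Put $w_0=re^{-r^2/4}$ and $w=w_0e^{-z^2/4}$. Differentiation shows that, while $0<\theta<\pi$,
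$$(wk)^{\textstyle\cdot}=-\frac{w\sin\theta\cos\theta}{r^2},\qquad w_0(r)\cos\theta=w_0(R)-\frac12\int_r^Rz\,w_0\sin\theta\,dr'.\tag{4.4}$$

Let $\mathcal R$ be the set of $R$ for which $\theta$ first leaves $(0,\pi/2)$ through $\pi/2$, at a point $(z_0,r_0)$ with $r_0>0$. At that point $k=z_0/2>0$, so $\mathcal R$ is open. By (4.4), $wk$ is smallest there. Thus $k\ge c\max(1,1/r)$, and $\theta$ increases to $\pi$ before $r$ can reach $0$. Let $z_\pi(R)$ be the value of $z$ when $\theta=\pi$.

*Large $R$ belong to $\mathcal R$.* While $\theta\le\pi/2$ and $r\ge R-1$, (4.4) gives $\cos\theta\le e^{-R(R-r)/3}$. Hence $\theta$ does not return to $0$, and $z\le C/R$. Since $|k|\le R$ initially, $z$ reaches $c/R$ within arclength $1/R$. If $\theta<\pi/2$ down to $r=R-1$, the integral in (4.4) would be at least $cR^{-1}e^{R/6}w_0(R)$. This would make $\cos\theta$ negative, a contradiction. So $R\in\mathcal R$ and $z_0\le C/R$.

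*For large $R$, $z_\pi(R)<0$.* Otherwise $0<z\le C/R$ on the whole open arc, along a sequence $R\to\infty$. By (4.4), the arcs are graphs $z_R(r)$ over intervals exhausting $(0,\infty)$, with slopes tending to $0$ locally uniformly. By Harnack's inequality, $z_R/z_R(1)$ subconverges to a positive solution of $(w_0v')'=-w_0v/2$ on $(0,\infty)$. This is impossible, because $v$ is strictly concave in the variable $\int dr/w_0$, which ranges over all of $\mathbb R$.

*The function $z_\pi$ also takes positive values.* The value $R=2$ gives the round sphere, so $2\notin\mathcal R$. Let $(R_*,\infty)$ be the unbounded component of $\mathcal R$, and let $R\downarrow R_*\geq2$. The arcs are convex and $k(0)\ge1/2$, so $z_0$ stays in a compact subset of $(0,\infty)$. We must have $r_0\to0$, since otherwise $R_*\in\mathcal R$. For $\theta\ge\pi/2$ and $z\ge0$ we have $k\ge(1/r_0-r_0/2)|\cos\theta|$, so $|dz/d\theta|\le2r_0$. Hence $z_\pi>0$ near $R_*$.

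Thus $z_\pi$ changes sign on a compact interval of $\mathcal R$. For finite $n$, the profile equation is a smooth $O(1/n)$ perturbation near these arcs, so its shooting function also has a zero. Reflecting the corresponding arc in $\{z=0\}$ gives a smooth convex closed curve in $\{r>0\}$. Rotating it gives a torus $S_n$ such that $\{\omega\in S_n\}$ is a minimal cone.

It suffices to prove Proposition 4.1 along a subsequence of any given sequence $n\to\infty$. We may therefore assume that $S_n$ converges smoothly to a self-shrinking torus $S=\partial D$. Note that $0\notin\overline D$.

### 4.3. Approximate ends

Fix a smooth invariant function $\varrho_0$ on $\mathbb R^3$ that is negative in $D$, positive outside $\overline D$, equal to the signed distance near $S$, and equal to $1$ for $|\omega|\ge B_0$. For a small invariant function $\phi(a,p)$, $p\in S$, put
$$\varrho[\phi]=\varrho_0-\eta(\omega)\,\phi(a,\pi(\omega)).$$
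Here $\pi$ is the projection onto $S$, and $\eta\geq0$ is an invariant cutoff, supported near $S$ and equal to $1$ in a smaller neighbourhood. The zero set of $\varrho[\phi]$ is the normal graph of $\phi$. Let $\mathcal N_n(\phi)$ be $-\mathcal M_n\varrho[\phi]$, evaluated on this graph.

Let $S_n$ be the graph of $\phi_n^0$. By (4.1), the linearization of $\mathcal N_n$ at $\phi^0_n$ is
$$\mathcal A_n=\tfrac2n\partial_a^2+\partial_a+\mathcal L_n .$$
On invariant functions, $\mathcal L_n$ is a Sturm–Liouville operator on half of the profile curve, with Neumann conditions. It converges smoothly to an operator $\mathcal L$ of the same kind. All eigenvalues are simple, so eigenvalues and eigenfunctions converge.

The flow $q\in\sqrt{\tau-1}\,S$ becomes extinct at $\tau=1$. For large $a$ it is the graph of
$$\phi_*=e^{-a}\chi+O(e^{-2a}),\qquad\chi=-\tfrac12\,p\cdot\nu .$$
Since $\mathcal N_\infty(\phi_*)=0$, we have $\mathcal L\chi=\chi$. Let $\mu\ge1$ be the largest eigenvalue of $\mathcal L$, with eigenfunction $\varphi>0$. Then $\mathcal A_n$ annihilates functions $e^{-\beta_na}\chi_n$ and $e^{-\alpha a}\varphi_n$, where
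$$\beta_n\to1,\qquad\chi_n\to\chi,\qquad\alpha=\alpha_n\to\mu,\qquad\varphi_n\to\varphi .$$

In this subsection, estimates include all derivatives and are uniform in $n$, and $o(1)$ refers to $n\to\infty$. We claim that on a fixed half-line of values of $a$ there are functions $\hat\phi_n$ with
$$\hat\phi_n\to\phi_*,\qquad\hat\phi_n-\phi_n^0=O(e^{-3a/4}),\qquad\mathcal N_n(\hat\phi_n)=o(1)\,e^{-(\mu+1)a}.\tag{4.5}$$

Start with $\phi_n^0+e^{-\beta_na}\chi_n+(\phi_*-e^{-a}\chi)$. Its error is $O(e^{-7a/4})$ and tends to zero locally, so it is $o(1)e^{-3a/2}$.

Suppose the error is $o(1)e^{-ba}$ with $b\geq3/2$. Choose $b'\in(b-\frac14,b)$ outside the spectrum of $\mathcal L$, and cut off the error near the left endpoint of the half-line. Conjugate by $e^{b'a}$, take the Fourier transform in $a$, and expand in eigenfunctions of $\mathcal L_n$. Then $\mathcal A_n$ becomes multiplication by
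$$\tfrac2n\zeta^2+\zeta+\mu_{j,n},\qquad\operatorname{Re}\zeta=-b',$$
where $\mu_{j,n}$ are the eigenvalues of $\mathcal L_n$. This multiplier is uniformly bounded away from zero: use its imaginary part if $|\operatorname{Im}\zeta|\ge1$, and its real part otherwise. The inverse commutes with $\partial_a$ and $\mathcal L_n$, so it is uniformly bounded in every Sobolev norm.

We obtain a correction of size $o(1)e^{-b'a}$, which leaves an error $o(1)e^{-(b'+3/4)a}$. Each step gains at least $1/2$ in the exponent, so finitely many steps give (4.5).

Put $\sigma=\mu+\frac12$ and, for $0<s\le1$,
$$\phi_s^\pm=\hat\phi_n+s\varphi_n(e^{-\alpha a}\pm e^{-\sigma a}).$$
Then
$$\mathcal N_n(\phi_s^\pm)=\mp\big(\tfrac12+o(1)\big)s\varphi_ne^{-\sigma a}+O\big(se^{-(\alpha+3/4)a}\big)+o(1)e^{-(\mu+1)a}.$$
Hence there is $a_0>0$ with the following property. For each $s_0\in(0,\frac12)$ and all $n\ge n(s_0)$, we have $\pm\mathcal N_n(\phi_s^\pm)<0$ for $a\ge a_0$ and $s\in[s_0,2s_0]$.

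### 4.4. The minimizers and property (a)

Minimize perimeter in the closed ball $\{a\le A\}$ with exterior datum $\{\varrho[\frac12(\phi_s^++\phi_s^-)]<0\}$. The largest minimizer is $G$-invariant.

Apply (4.3) on $[a_0,A+1]$ with $\varepsilon=0$, to this set with $\varrho[\phi_s^+]$, and to its complement with $-\varrho[\phi_s^-]$. This is allowed because the pieces removed in the proof of (4.3) lie in $\{a\le A\}$. Letting $A\to\infty$ along a subsequence gives a $G$-invariant entire minimizer $E_s$ with
$$\{\varrho[\phi_s^-]<-Be^{-\kappa(a-a_0)}\}\subset E_s\subset\{\varrho[\phi_s^+]\le Be^{-\kappa(a-a_0)}\}\qquad\text{in }\{a>a_0\}.\tag{4.6}$$
Here $B$ is fixed, and $\kappa$ can be as large as we wish if $n$ is large.

Let $a_1=a_0+1$, and write $\tau_i=e^{a_i}$. By (4.6), for $n\ge n(s_0)$ the slice of $E_s$ at $a=a_1$ contains the $cs_0$-neighbourhood of $\sqrt{\tau_1-1}\,D$ in the variable $q$. The slice of $\overline E_s$ lies in its $Cs_0$-neighbourhood. The constants $c$ and $C$ do not depend on $s_0$.

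*The set $\overline E_s$ avoids $\{x=0\}$.* Fix $a_2\in(0,a_1)$ with $B_0^2(\tau_2-1)\le1$. Apply (4.3) on $[a_2/2,a_1]$ to $\varrho=\varrho_0(q/\sqrt{\tau-1})$. Its zero set moves by mean curvature, so $\mathcal M_n\varrho=O(1/n)$ there, and we may take $\varepsilon=C's_0$. Choose the exponent in this application large, then $s_0$ small, and then $n$ large. We get $\varrho<1$ on $\overline E_s\cap\{a_2\le a\le a_1\}$. This fixes $s_0$.

It follows that $|\omega|\le B_0$ on $\overline E_s\cap\{a\ge a_2\}$, and that $|q|\le1$ on $\overline E_s\cap\{a=a_2\}$. The Hessian of $|q|^2-3\tau$ has trace at least $1$ on every hyperplane. By (F4), $|q|^2-3\tau\le-2$ on $\overline E_s\cap\{\tau\le\tau_2\}$. Since $|q|^2=2n\tau$ on $\{x=0\}$, the claim follows.

*The set $E_s$ meets $\{q=0\}$.* Fix $\omega_0\in D$. Choose $a_3\in(0,a_1)$ so small that $q_0=\sqrt{\tau_3-1}\,\omega_0$ satisfies $|q_0|<cs_0$. Apply (4.3) to the complement of $E_s$ on $[a_3/2,a_1]$, with
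$$\varrho=-\varrho_0\big((q+q_0)/\sqrt{\tau-1}\big),\qquad\varepsilon=O(1/n).$$
Choose the exponent and then $n$ large. We get $\varrho<-\varrho_0(\omega_0)$ on the complement of $E_s$ at $a=a_3$. But $\varrho=-\varrho_0(\omega_0)$ at the points with $a=a_3$ and $q=0$, so these points belong to $E_s$.

Finally, $E_s\cap\{q=0\}$ is bounded, by (4.6) and because $0\notin\overline D$. So every $E_s$ satisfies (a).

The singular set of $\Gamma_s=\partial E_s$ is $G$-invariant and has dimension at most $n-7$. Orbits with $x\ne0$ have dimension at least $n-3$. Hence $\Gamma_s$ is smooth.

### 4.5. Properties (b)–(e)

Fix $\kappa>\sigma$ large enough for (4.6) and for Lemma 4.2 applied to $\pm\varrho[\phi_n^0]$. Then fix $n$ large. Put $\Phi_0=e^{\kappa a}\varrho[\phi_n^0]$. By (4.2), it has the properties required in (b) and (c).

By (4.6), (F2) and Schauder estimates, $\Gamma_s$ is the graph of a function $\psi_s$ for $a\ge a_*$, with $a_*$ independent of $s$. Moreover,
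$$\psi_s-\phi_n^0=O(e^{-3a/4})\ \text{ with all derivatives},\qquad\psi_s=\hat\phi_n+s\varphi_ne^{-\alpha a}+O(e^{-\sigma a}).\tag{4.7}$$
There are no compact minimal hypersurfaces, so $\Gamma_s$ is connected. For $s<s'$, the set $E_s\setminus E_{s'}$ is bounded by (4.7). Comparing with the intersection and the union, and using (U) and (F3), gives $\overline E_s\subset E_{s'}$.

Fix a point of the end. Choose $s_*\in(s_0,2s_0)$ at which the increasing function $s\mapsto\psi_s$, evaluated at this point, is differentiable. Set $E=E_{s_*}$.

As $s\to s_*$ from either side, $E_s$ converges to a minimizer nested with $E$. Its boundary is smooth and connected, for the same reasons as before, and it touches $\Gamma$. So the limit is $E$. By Harnack's inequality, the normal displacements of $\Gamma_s$, divided by $s-s_*$, subconverge as $s\downarrow s_*$ to a Jacobi field $J\ge0$ on $\Gamma$.

To bound $J$ from below, consider $v_s=(\psi_s-\psi_{s_*})/(s-s_*)>0$. It solves a linear elliptic equation whose coefficients differ from those of $\mathcal A_n$ by $O(e^{-3a/4})$, uniformly in $s$. After increasing $a_*$, the function $e^{-\sigma a}\varphi_n$ is a positive supersolution, so the comparison principle holds. Also,
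$$\tfrac12\varphi_ne^{-\alpha a}\big(1-e^{-(\sigma-\alpha)(a-a_*)}\big)$$
is a subsolution. It lies below $v_s$ at $a=a_*$ and, by (4.7), near infinity. Hence it lies below $v_s$ for all $a\geq a_*$. Therefore $J>0$ and
$$J\ge c|\xi|^{1-2\alpha}.\tag{4.8}$$

*Property (e).* By the Lockhart–McOwen theory [11], in its Hölder form, the operator in (e) is Fredholm for $b$ outside a discrete set. Its cokernel consists of the Jacobi fields that are $O(|\xi|^{2-n-b})$. For large $n$ such a field is $o(J)$, so it vanishes by the maximum principle applied to its quotient by $J$.

*Properties (b) and (c).* Near infinity put $\tilde\Phi=e^{\kappa a}\varrho[\psi_{s_*}]$, and on $\Gamma$ put $V_\infty=1/|\nabla\tilde\Phi|$. The blow-downs of $\tilde\Phi$ converge smoothly to $\Phi_0$. So (1.2) gives $LV_\infty<0$ for $|\xi|\geq R$, if $R$ is large. By (4.8), $V_\infty=O(|\xi|^{1-2\kappa})=o(J)$.

Choose $\delta>0$ and $R'>R$ such that $\delta J<V_\infty$ on $\Gamma\cap\partial B_R$ and $\delta J>V_\infty$ on $\Gamma\cap\partial B_{R'}$. Since $J>0$, we can solve $Lv=-1$ on a neighbourhood of $\Gamma\cap\overline B_{R'}$. Add a small multiple of $v$ to $\delta J$, and join the result to $V_\infty$ in the annulus by a smooth, concave, monotone, one-homogeneous regularization of the minimum. This gives an invariant function $V>0$ on $\Gamma$ with $LV<0$, equal to $V_\infty$ near infinity.

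A partition of unity now gives an invariant defining function $\Phi_1$ of $E$ that equals $\tilde\Phi$ near infinity and has $|\nabla\Phi_1|=1/V$ on $\Gamma$. Then (b) follows from (4.7), and (c) from (1.2).

*Property (d).* For $s>s_*$, (4.7) gives $\Phi_1\ge c(s-s_*)e^{(\kappa-\alpha)a}$ outside $E_s$ when $a$ is large. So we may take $E'=E_s$ with $s\downarrow s_*$. For the complement, use $s\uparrow s_*$. ∎

## 5. A singular hypersurface with smooth mean curvature

Fix $n$ as in Proposition 4.1. Let $N=n+2$, and write points of $\mathbb R^N$ as $(\xi,y)$. Put
$$Z_0=\{0\}\cup\{1/j:j\ge1\},\qquad Z=\{0\}\times Z_0 .$$
Choose $\gamma\in C^\infty(\mathbb R)$ with zero set $Z_0$, equal to $1$ outside a compact set. Let $\lambda=\exp(-1/\gamma^2)$, extended by zero on $Z_0$. Then
$$|\lambda^{(j)}|\le C_{j,\varepsilon}\lambda^{1-\varepsilon}\qquad\text{for all }j\text{ and }\varepsilon>0.\tag{5.1}$$
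For $m>0$ write $\Phi_m(\xi)=m^{2\kappa}\Phi_1(\xi/m)$.

**Proposition 5.1.** *There are $G$-invariant functions $h\in C^\infty(\mathbb R^N)$ and $\Phi\in C(\mathbb R^N)\cap C^\infty(\mathbb R^N\setminus Z)$ with the following properties.*

**(i)** *The set $U=\{\Phi<0\}$ is bounded and has finite perimeter, and $Z\subset\partial U=\{\Phi=0\}$. On $\partial U\setminus Z$ we have $\nabla\Phi\ne0$ and $\mathcal H\Phi=h$.*

**(ii)** *If $r_i\downarrow0$ and $\lambda(y_i)/r_i\to m\in[0,1]$, then*
$$r_i^{-2\kappa}\Phi(r_i\xi,\,y_i+r_iy)\to\Phi_m(\xi)$$
*locally smoothly, on $\mathbb R^N$ if $m>0$, and on $\{\xi\ne0\}$ if $m=0$.*

**(iii)** *There are nonempty sets $O_j\subset U\cap\{q=0,\ x\ne0\}$ that converge to the origin, are open in $\{q=0\}$, and have relative boundary contained in $\partial U$.*

*Proof.* We correct the hypersurface with slices $\lambda(y)\Gamma$ until its mean curvature vanishes to infinite order at $Z$.

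*Symbol classes.* For $p\in\Gamma$ and $\lambda(y)>0$, put $\rho=\lambda|p|$. Fix $\beta\in(0,1)$ such that no number $k-\beta$ with $k\in\mathbb N$ is exceptional in (e). Let $\mathcal S^k$ consist of the invariant functions, or equivariant tensor fields, defined for small $\rho$ and satisfying
$$|\nabla_p^i\partial_y^j\psi|\le C_{i,j,\varepsilon}\,\lambda^{-\varepsilon}|p|^{-\beta-i}\rho^k\qquad\text{for all }i,j\text{ and }\varepsilon>0 .$$
Since $|p|\ge c>0$ on $\Gamma$, we have $\mathcal S^k\mathcal S^l\subset\mathcal S^{k+l}$. For $k\geq1$, elements of $\mathcal S^k$ tend to zero with $\rho$. By (5.1), multiplication by $\lambda'/\lambda$ preserves $\mathcal S^k$.

By (b), $\nabla^jA=O(|p|^{-1-j})$ and $\nabla^j(p\cdot\nu)=O(|p|^{-j})$. Also, $\Gamma$ has a tubular neighbourhood of width $c|p|$.

*The mean curvature.* For $\psi\in\mathcal S^3$ consider the hypersurface
$$(p,y)\mapsto\big(\lambda p+\psi\,\nu(p),\ y\big).\tag{5.2}$$
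Let $\nu_\psi$ and $H^{\rm sl}$ be the normal and the mean curvature of its slices, and let $v=(\lambda'p+\psi_y\nu)\cdot\nu_\psi$ be their normal velocity. Let $\mathcal D=\partial_y-T\cdot\nabla_p$ be the derivative along trajectories normal to the slices. Using the signed distance to the slices as a defining function, we find that the mean curvature of (5.2) is
$$H(\psi)=\frac{H^{\rm sl}}{(1+v^2)^{1/2}}-\frac{\mathcal Dv}{(1+v^2)^{3/2}} .$$

The quantities $\nu_\psi$ and $\rho H^{\rm sl}$ are smooth functions of $\rho^{-1}(\psi,|p|\nabla\psi,|p|^2\nabla^2\psi)\in\mathcal S^2$, with scale-invariant bounds in $p$. Since $\Gamma$ is minimal,
$$\nu_\psi-\nu\in\mathcal S^2,\qquad H^{\rm sl},\,v\in\mathcal S^1,\qquad T-(\lambda'/\lambda)\,p^\top\in|p|\,\mathcal S^2 .$$
Now add $\chi\in\mathcal S^{k+2}$ to $\psi$, with $k\ge1$. This changes $\nu_\psi$ and $T/|p|$ by elements of $\mathcal S^{k+1}$. It changes $v$ and $\mathcal Dv$ by elements of $\mathcal S^{k+2}$. It changes $H^{\rm sl}$ by $-\lambda^{-2}L_\Gamma\chi$ modulo $\mathcal S^{k+2}$. Therefore
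$$H(0)\in\mathcal S^1,\qquad H(\psi+\chi)-H(\psi)+\lambda^{-2}L_\Gamma\chi\in\mathcal S^{k+2}.\tag{5.3}$$

*Solving to infinite order.* Suppose $H(\psi)\in\mathcal S^k$, and cut it off in $\rho$. Its $y$-derivatives have norm $O(\lambda^{k-\varepsilon})$ in $C^{0,1/2}_{k-\beta}$. For each $y$, apply the right inverse from (e), averaged over $G$, and multiply by $\lambda^2$. With Schauder estimates, this gives $\chi_{k+2}\in\mathcal S^{k+2}$. By (5.3), $H(\psi+\chi_{k+2})\in\mathcal S^{k+2}$.

Starting from $\psi=0$ we obtain $\chi_3,\chi_5,\dots$, which we sum as in Borel's lemma. Let $\eta$ be a cutoff equal to $1$ near $0$. Each $\mathcal S^{k-1}$ seminorm of $\eta(\rho/\delta)\chi_k$ tends to zero with $\delta$. So if $\delta_k\to0$ fast enough, then $\psi=\sum_k\eta(\rho/\delta_k)\chi_k$ differs from $\sum_{k\le l}\chi_k$ by an element of $\mathcal S^{l+1}$, for every odd $l$. By (5.3), $H(\psi)\in\bigcap_k\mathcal S^k$.

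*Extension.* Extend $\psi\nu$ and $H(\psi)$ constantly along the normals of $\lambda\Gamma$, and cut them off at distance $c\rho$. Call the extensions $\Psi$ and $h$, and set them equal to zero where $\lambda=0$. By (5.1), the extension of an element of $\mathcal S^k$ has derivatives $\partial_\xi^i\partial_y^j$ bounded by $C\lambda^{\beta-\varepsilon}|\xi|^{k-\beta-i}$. So $h$ is smooth in a neighbourhood of $Z$, and $\Psi$ is smooth there except on $Z$. Near $Z$, the map $\xi\mapsto\xi-\Psi(\xi,y)$ is an equivariant diffeomorphism, $C^1$-close to the identity.

Near $Z$ define
$$\Phi(\xi,y)=\Phi_{\lambda(y)}\big(\xi-\Psi(\xi,y)\big).$$
For $|\xi|\ge\lambda$, property (b) and (5.1) give
$$|\partial_\xi^i\partial_y^j(\Phi_\lambda-\Phi_0)|\le C\lambda^{1-\varepsilon}|\xi|^{2\kappa-1-i},$$
with $\varepsilon=0$ allowed when $j=0$. Hence $\Phi$ is continuous, and smooth off $Z$. Its zero set in $\{\lambda>0\}$ is (5.2). So $\mathcal H\Phi=h$ there, and by continuity on the whole zero set minus $Z$.

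In (ii) we have $\operatorname{dist}(y_i,Z_0)\to0$, and so $\lambda(y_i+r_iy)/r_i\to m$ locally smoothly. The bounds on $\Psi$ and $\Phi_\lambda-\Phi_0$ then give (ii).

To define $\Phi$ globally, replace it by $\vartheta\Phi+c(1-\vartheta)$, where $\vartheta$ is an invariant cutoff equal to $1$ near $Z$. By Sard's theorem we can choose $c>0$ so that $0$ is a regular value off $Z$. Extend $h$ by a partition of unity so that it equals the mean curvature on $\partial U\setminus Z$. The perimeter of $U$ is finite, because the slices of (5.2) have bounded area and bounded normal velocity. This proves (i).

Finally, for large $j$ let $O_j$ be the part of $U\cap\{q=0\}$ with $|\xi|$ less than a small fixed constant and $\frac1{j+1}<y<\frac1j$. The equivariant diffeomorphism $\xi\mapsto\xi-\Psi$ preserves $\{q=0\}$ and $\{x=0\}$. By (a), $O_j$ is nonempty, avoids $\{x=0\}$, and lies in $\{|\xi|\le C\lambda(y)\}$. This proves (iii). ∎

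## 6. Making $\partial U$ a level set

If $u$ is the minimizer for $f$ on $\Omega$, then $\ell u(\ell\,\cdot)$ is the minimizer for $\ell f(\ell\,\cdot)$ on $\Omega/\ell$. After a translation and a dilation, we may therefore assume that $\overline U\subset\Omega$.

Choose a smooth invariant function $\zeta$, positive off $Z$, that vanishes so fast at $Z$ that $\zeta\Phi$ is smooth. Our datum is
$$f=h-K\zeta\Phi\in C^\infty(\mathbb R^N).$$

**Proposition 6.1.** *If $K$ is large, there is $C$ such that every minimizer $F$ of $\mathcal E_t$ with $|t|\le1$ satisfies $|\Phi|\le C|t|$ on $F\triangle U$.*

*Proof.* The two sides of $\partial U$ are treated in the same way, by passing to complements. So suppose that there are $K_i\to\infty$ and minimizers $F_i$ at levels $|t_i|\le1$ with
$$M_i:=\max_{\overline F_i}\Phi=\Phi(P_i)>i|t_i|.\tag{6.1}$$

Outside $U$ we have $f\le h$. Hence
$$\operatorname{Per}(F_i;\Omega)\le\operatorname{Per}(F_i\setminus Y;\Omega)+C|Y|\qquad\text{for }Y\subset F_i\setminus U,\tag{6.2}$$
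with $C$ independent of $i$. Removing balls and using the relative isoperimetric inequality gives the usual one-sided estimates
$$|F_i\cap B_r|\ge cr^N,\qquad\operatorname{Per}(F_i;B_r\cap\Omega)\le Cr^{N-1},$$
for small balls centred on $\overline F_i$ and disjoint from $U$. Comparison with $U$ gives $K_i\int_{F_i\triangle U}\zeta|\Phi|\le C$. So, along a subsequence, $P_i\to P\in\partial U$.

Whenever $\nabla\Phi(P_i)\ne0$, (F4) gives
$$(\mathcal H\Phi-h)(P_i)+K_i\zeta(P_i)M_i\le|t_i|.\tag{6.3}$$
If $P\notin Z$, then $\zeta\ge c$ and $|\mathcal H\Phi-h|\le C|\Phi|$ near $P$. Then (6.3) contradicts (6.1).

So $P\in Z$. Write $P_i=(\xi_i,y_i)$ and $r_i=|\xi_i|+\lambda(y_i)\to0$. Along a subsequence, $\lambda(y_i)/r_i\to m$ and $\xi_i/r_i\to\xi_*$, with $|\xi_*|+m=1$. Let $\tilde\Phi_i$ be the rescaled functions in (ii).

**Case 1: $m=0$ or $\Phi_m(\xi_*)=0$.** Near $(\xi_*,0)$ we have $\nabla\Phi_m\neq0$. The functions $\mathcal H\tilde\Phi_i-r_ih(r_i\xi,y_i+r_iy)$ vanish on $\{\tilde\Phi_i=0\}$ and converge smoothly to $\mathcal H\Phi_m$. Their quotients by $\tilde\Phi_i$ therefore converge to $\mathcal H\Phi_m/\Phi_m$, which is positive by (c). Thus
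$$(\mathcal H\Phi-h)(P_i)\ge c\,r_i^{-1-2\kappa}M_i .$$
Again (6.3) contradicts (6.1).

**Case 2: $m>0$ and $\Phi_m(\xi_*)>0$.** After a fixed dilation we may take $m=1$. In $\{\Phi_1>0\}\times\mathbb R$, the rescaled sets subconverge to a set $F\subset\{\Phi_1\le M\}\times\mathbb R$, for some finite $M$. The density estimate gives $|F|>0$. By (6.2), removing a compactly contained piece from $F$ cannot decrease its perimeter.

Take $E'$ as in (d), and choose an open set $O$ with
$$\{\Phi_1\le M\}\setminus E'\subset O\Subset\{\Phi_1>0\}.$$
For the slices $F_y$ put
$$e(y)=|F_y\setminus E'|,\qquad d(y)=\operatorname{Per}(F_y\cup E';O)-\operatorname{Per}(E';O)\ge0 .$$
Write $\hat E=E'\times\mathbb R$, and compute perimeters in $O\times(y_1,y_2)$. For almost all $y_1<y_2$, slicing, submodularity and the removal property give, in this order,
$$\int_{y_1}^{y_2}d\ \le\ \operatorname{Per}(F\cup\hat E)-\operatorname{Per}(\hat E)\ \le\ \operatorname{Per}(F)-\operatorname{Per}(F\cap\hat E)\ \le\ e(y_1)+e(y_2).$$

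Since $e$ is bounded, $d$ is integrable. So we can let $y_1\to-\infty$ and $y_2\to\infty$ along sequences on which $d\to0$. By $BV$ compactness and (U), $e\to0$ along these sequences. Hence $d=0$ almost everywhere, and (U) gives $F\subset E'\times\mathbb R$. Letting $E'\to E$ yields $|F|=0$, a contradiction. ∎

## 7. Proof of Theorem B

Fix $K$ as in Proposition 6.1. The minimizer $u$ is Lipschitz by (1.1). By (F1) and Proposition 6.1,
$$E_0^\pm=U,\qquad u=0\ \text{ on }\partial U,\qquad u\ge\min\{1,c|\Phi|\}\ \text{ in }U.\tag{7.1}$$
For $t>0$, the sets $E_t^\pm$ are the extreme minimizers among subsets of $U$. They are therefore $G$-invariant.

### Step 1. There are infinitely many flat zones

By (iii) and (7.1), $u|_{O_j}$ attains a maximum $t_j>0$ at some $P_j\in O_j$, and $t_j\to0$. We claim that $|\{u=t_j\}|>0$.

Suppose not. Then $E_{t_j}^-=E_{t_j}^+=:F$, and (2.1) gives $\{u=t_j\}=\partial F$. The orbit of $P_j$ has dimension $n-3>N-8$, so $P_j$ is a regular point of $\partial F$.

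The element $q\mapsto-q$ of $G$ fixes $P_j$, so it fixes the inner normal of $F$ at $P_j$. This normal is therefore tangent to $\{q=0\}$. Moving slightly along it, we stay in $O_j$ and enter $F$, where $u>t_j$. This contradicts the choice of $t_j$.

### Step 2. The flat zones extend away from $Z$

By Step 1, $E_{t_j}^-\ne E_{t_j}^+$. Hence one of the two boundaries has regular points that do not lie on the other. Let $T_j$ be the set of these points. By (F3), it is a union of components of the regular part of that boundary.

The singular set has zero $(N-2)$-dimensional measure, and the area ratios are bounded. By the standard cutoff argument, the first variation formula holds on $T_j$, with bounded mean curvature $f-t_j$. The vector field $(\xi,0)$ has tangential divergence at least $n$. Therefore
$$n\,|T_j|\le C\int_{T_j}|\xi| .$$
So $T_j$ contains a point $Q_j$ with $|\xi|\ge c>0$. Along a subsequence, $Q_j\to Q\in\partial U\setminus Z$.

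By (F2), in a fixed cylinder around $Q$ the hypersurfaces $\partial E_{t_j}^\pm$ are graphs converging to $\partial U$. They differ at $Q_j$, so by (F3) they are disjoint throughout the cylinder. Between them, $u=t_j$.

### Step 3. The variation is infinite

Take any segment parallel to the axis of this cylinder. Parametrize it by arclength $s$, so that $s=0$ on $\partial U$ and $s>0$ in $U$.

By Step 2, $u'=0$ on a sequence of nontrivial intervals in $\{s>0\}$ that converge to $0$. If $u'$ had bounded variation near $0$, it would have an essential right limit at $0$, and this limit would be zero. Then $u(s)=o(s)$. But $\nabla\Phi\ne0$ near $Q$, so (7.1) gives $u(s)\ge cs$ for small $s>0$.

Thus $u'$ has infinite variation on every such segment. By the slicing theorem for $BV$ functions, $\nabla u$ is not of bounded variation in any neighbourhood of $Q\in\Omega$. Since $N=n+2$ and $n$ is any sufficiently large integer, Theorem B follows. ∎
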